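\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools,hyperref}

\newtheorem{lm}{Lemma}[section]
\newtheorem{thm}[lm]{Theorem}
\newtheorem{prp}[lm]{Proposition}
\newtheorem{cor}[lm]{Corollary}
\newtheorem{fact}[lm]{Fact}

\newcommand{\MOD}{\mathsf{MOD}}
\newcommand{\AND}{\mathsf{AND}}
\newcommand{\OR}{\mathsf{OR}}
\newcommand{\DISJ}{\mathsf{DISJ}}
\newcommand{\FIRST}{\mathsf{FIRST}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\crk}{crk}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\per}{per}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{Modular Circuits of Depth Three with a Composite Output Gate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove lower bounds $2^{\Omega(n)}$ for $\MOD_m\circ\MOD_{m'}\circ\AND_2$-circuits, with arbitrary fixed moduli $m$ and $m'$, that compute explicit functions in $AC^0$.
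The output gate may accept one residue, all residues but one, or any set that can be decided by looking at one prime factor of $m$ at a time.

The main step concerns three-party set disjointness.
Over every field, each function that is nonzero exactly on the disjoint triples has exponential cylinder rank, whatever its nonzero values are.
It follows that three-party disjointness has linear nondeterministic communication complexity in the number-on-the-forehead model.
We also get exponential lower bounds for composite modular gates over arbitrary threshold gates, and for programs over finite groups whose Fitting quotient has class at most two.
The proofs use OpenAI's theorem on Euclidean spectral points for tensors.
\end{abstract}

\maketitle

\section{Introduction}

A gate $\MOD_m^A$ adds its Boolean inputs and checks whether the sum, taken modulo $m$, lies in the set $A\subseteq\Z_m$.
As in the paper of Idziak, Kawa\l{}ek and Krzaczkowski \cite{IKK}, each gate has its own accepting set and multiple wires are allowed.
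In a $\MOD_m^A\circ\MOD_{m'}\circ\AND_d$-circuit the output gate $\MOD_m^A$ reads $\MOD_{m'}$-gates, and these read arbitrary functions of at most $d$ inputs.
The size of a circuit is the number of its gates.

For $d=1$ there are strong lower bounds.
If $m$ is a prime power, then $\AND$ needs exponential size \cite{BST}.
Caussinus \cite{Cau} proved the same for every $m$ when $A=\Z_m-\{0\}$.
Rank arguments apply to equality and related functions \cite{KrW}, and Tomar \cite{Tom} has recently treated $\MOD_q$ and inner product modulo $q$ for composite $m$.
The accepting set matters here.
Building on \cite{BBR}, the paper \cite{IKK} shows that if $m$ has $\omega$ different prime factors, then the set $A=\{0\}$ lets a circuit of depth two compute any 3-CNF formula with $\ell$ clauses in size $2^{O(\ell^{1/\omega}\log\ell)}$.

Much less is known for $d=2$, since one middle gate can then have a communication matrix of nearly full rank.
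The Constant Degree Hypothesis of \cite{BST} predicts that, for prime $m$ and fixed $d$, the function $\AND$ still needs exponential size.
It is open for every $d\geq2$.
The known lower bounds for $\AND$ restrict the wiring of the middle gates \cite{GT} or assume that the circuit is symmetric \cite{KW,Pago}.

We do not settle this hypothesis.
We prove exponential lower bounds for $d=2$, with no restriction on the wiring and with composite $m$, for two functions that are somewhat harder than $\AND$.
The first is the 3-CNF formula
\[
\DISJ_n(x,y,z)=\bigwedge_{j=1}^n\neg(x_j\wedge y_j\wedge z_j),\qquad x,y,z\in\{0,1\}^n .
\]
The triples that satisfy it are called \emph{disjoint}.

\begin{thm}\label{thm:cnf}
Fix $m,m'\geq2$, and suppose that $A\subseteq\Z_m$ omits exactly one residue or that $m$ is a prime power.
Then $\MOD_m^A\circ\MOD_{m'}\circ\AND_2$-circuits computing $\DISJ_n$ have size $2^{\Omega(n)}$.
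The same holds for $\OR\circ\MOD_m^A\circ\MOD_{m'}\circ\AND_2$-circuits, with unbounded fan-in of the $\OR$-gate.
\end{thm}

By the construction from \cite{IKK}, this fails for $A=\{0\}$ as soon as $m$ has two prime factors.
Our second function handles both accepting sets, and many others.
Let $\FIRST_n(x,y,z)$ be $1$ if the least $j$ with $x_j=y_j=z_j=1$ exists and is odd, and $0$ otherwise.
This is a variant of Beigel's odd-max-bit function \cite{Bei}, and it lies in $AC^0$.

Call $A\subseteq\Z_m$ \emph{sequential} if membership in $A$ is decided by a decision list in which each test depends only on the residue modulo one prime power dividing $m$.
Different tests may use different primes.
Singletons, cosets of subgroups, the set of units, and the complements of all these sets are sequential.
So are $46$ of the $64$ subsets of $\Z_6$.

\begin{thm}\label{thm:seq}
Fix $m,m'\geq2$ and a sequential set $A\subseteq\Z_m$.
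Then $\MOD_m^A\circ\MOD_{m'}\circ\AND_2$-circuits computing $\FIRST_n$ have size $2^{\Omega(n)}$.
\end{thm}

To our knowledge, no superpolynomial lower bound for a function in P was known for such circuits when $m$ has two different prime factors, even for $m=m'=6$ and $A=\{0\}$.

Both theorems come from a statement about supports.
For a function $f$ from $X\times Y\times Z$ to a commutative ring $K$, the \emph{cylinder rank} $\crk_K f$ is the least $r$ such that
\[
f(x,y,z)=\sum_{i=1}^r\alpha_i(x,y)\,\beta_i(x,z)\,\gamma_i(y,z)
\]
for some $K$-valued functions $\alpha_i,\beta_i,\gamma_i$.

\begin{thm}\label{thm:support}
There is an absolute constant $c>0$ with the following property.
Let $K$ be any field, and let $f:(\{0,1\}^n)^3\to K$ be nonzero exactly on the disjoint triples.
Then $\crk_K f\geq2^{\lfloor cn\rfloor}$.
\end{thm}

The two-party analogue of this minimum over all $f$ with a given support is the nondeterministic rank \cite{dW}, for which a triangular submatrix gives the lower bound.
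We need the freedom in the nonzero values because of composite moduli.
Each prime factor of $m$ is responsible for only a part of the accepted inputs, and we lose control of the values when we enlarge this part to the whole set.

Theorem \ref{thm:support} also has a consequence in communication complexity.
In the number-on-the-forehead model, three-party disjointness is known to need $\Omega(n)$ bits deterministically \cite{RY}.
The best nondeterministic lower bound we know of is $\Omega(\sqrt n)$ \cite{She}.

\begin{cor}\label{cor:nof}
The nondeterministic number-on-the-forehead communication complexity of three-party set disjointness is $\Theta(n)$.
\end{cor}

Our main tool is a theorem from two recent preprints of OpenAI \cite{OAI1,OAI2}, which we state as Theorem \ref{thm:euclid} and use without proof.
All our lower bounds depend on it.
It has already been applied to linear circuits and matrix rigidity \cite{OAI2,PH,Tom}.
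The application closest to ours is the exponential lower bound of Liu and Zhou \cite{LZ} on stabilizer rank, which concerns exact linear combinations of quadratic phases over $\mathbb C$.
The new step here is Lemma \ref{lm:key}, which uses only the zeros of a function.

Section \ref{sec:wires} states the cited theorem, Section \ref{sec:test} proves Theorem \ref{thm:support}, and Section \ref{sec:primes} proves the circuit lower bounds.
Section \ref{sec:concl} gives applications to threshold gates and finite groups.
Two routine proofs are left to Section \ref{sec:routine}.

\section{Wires are paid for by length}\label{sec:wires}

Let $K$ be an algebraically closed field.
Take a rectangle of height $h$ and width $w$, where $h+w=1$.
We use five \emph{sites}: the left corners $P^+,P^-$, the right corners $Q^+,Q^-$, and the centre $O$.
The sign $+$ marks the upper corners.

A \emph{tensor} is an element of $\bigotimes_v V_v$, with one finite-dimensional $K$-space $V_v$ for each site $v$.
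Factors of dimension one are left out of the notation.
A tensor $T$ is a \emph{restriction} of $T'$ if it is obtained from $T'$ by applying a linear map at each site.
Direct sums and tensor products are formed site by site.

A \emph{spectral point} is a function $\Phi$ from tensors to nonnegative reals that is additive on direct sums, multiplicative on tensor products, equal to $1$ on the scalar $1$, and does not increase under restriction.
We call $\Phi(T)$ the \emph{price} of $T$.
If $T$ and $T'$ lie in the same space, then $T+T'$ is a restriction of $T\oplus T'$.
Therefore
\begin{equation}\label{eq:subadd}
\Phi(T+T')\leq\Phi(T)+\Phi(T').
\end{equation}

We write $|i\rangle_v$ for the basis vectors at the site $v$.
For a set $W$ of sites, the \emph{copy tensor}
\[
\Delta_W(r)=\sum_{i=1}^r\ \bigotimes_{v\in W}|i\rangle_v
\]
gives the same index to all the sites in $W$.
For two sites it is called a \emph{wire}.
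Let $\per(W)$ be the perimeter of the convex hull of $W$, which for a segment is twice its length.
For a matrix $M$ over $K$ put
\[
C_M=\sum_{x,y}M(x,y)\,|x\rangle_{P^+}|x\rangle_{P^-}|y\rangle_{Q^+}|y\rangle_{Q^-}.
\]

The next theorem is a special case of \cite[Theorems 2.1 and 2.2]{OAI2}, which rest on \cite[Theorem 1.1]{OAI1}.
We follow the account of these results in \cite{Tom}.

\begin{thm}[OpenAI]\label{thm:euclid}
For every algebraically closed field $K$ and every rectangle as above there is a spectral point $\Phi$ such that
\begin{enumerate}
\item $\Phi(\Delta_W(r))=r^{\per(W)/2}$ for every set $W$ of at least two sites and every $r\geq1$,
\item $\Phi(C_H)=N^{h+\sqrt{h^2+w^2}}$ whenever $H$ is the character table over $K$ of an abelian group whose order $N$ is invertible in $K$.
\end{enumerate}
\end{thm}

We need only one rectangle.
From now on $h=12/17$ and $w=5/17$, so the diagonal has length $13/17$.
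The prices are as follows.
\[
\begin{array}{l|l}
\text{tensor}&\text{price}\\\hline
\Delta_{\{P^+,P^-\}}(r),\quad\Delta_{\{Q^+,Q^-\}}(r)&r^{12/17}\\
\Delta_{\{P^+,Q^+\}}(r),\quad\Delta_{\{P^-,Q^-\}}(r)&r^{5/17}\\
\Delta_{\{P^+,P^-,O\}}(r),\quad\Delta_{\{Q^+,Q^-,O\}}(r)&r^{25/34}\\
C_H&N^{25/17}
\end{array}
\]
As in \cite{OAI2}, matrices of low rank are cheap.

\begin{lm}\label{lm:lowrank}
If $L$ is an $N\times N$ matrix of rank at most $N^{1/10}$, then $\Phi(C_L)\leq N^{25/17}\cdot N^{-1/34}$.
\end{lm}

\begin{proof}
We may assume $L\neq0$.
Write $L(x,y)=\sum_{i=1}^r a_i(x)b_i(y)$ with $r\leq N^{1/10}$.
Take a wire carrying $x$ between $P^+$ and $P^-$, a wire carrying $y$ between $Q^+$ and $Q^-$, and a wire carrying $i$ between $P^+$ and $Q^+$.
Apply $|x,i\rangle\mapsto a_i(x)|x\rangle$ at $P^+$ and $|y,i\rangle\mapsto b_i(y)|y\rangle$ at $Q^+$.
The result is $C_L$, so $\Phi(C_L)\leq N^{24/17}r^{5/17}\leq N^{49/34}$.
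\end{proof}

\section{A cheap test would save too much wire}\label{sec:test}

In this section we prove Theorem \ref{thm:support}.
Note first that cylinder rank is subadditive, and submultiplicative under pointwise products.
It does not grow when we extend the field, or when we replace each of the three arguments by a function of that argument alone.

Here is the idea.
A character table is the sum of a matrix of low rank and a few sparse matrices.
In each sparse matrix a part $e$ of the column index is determined by the row index $x$ and the remaining part $u$.
So there is no need to share $e$ along the long side of the rectangle.
We can guess it twice, once on each short side, and test both guesses.
A test of small cylinder rank can be carried out although no site sees all of $x,u,e$.
It multiplies the correct guesses by scalars that we do not control, but these depend only on $x$ and $u$, so the centre can remove them.
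This would make the character table cheaper than Theorem \ref{thm:euclid} allows.

Call a matrix $S$ with columns indexed by $U\times E$ \emph{single-valued} if for every row $x$ and every $u\in U$ there is at most one $e\in E$ with $S(x,(u,e))\neq0$.
The next fact combines the interpolation argument of Alman and Williams \cite{AW} with random binning in the style of Slepian and Wolf \cite{SW}.
It is proved in Section \ref{sec:routine}.

\begin{fact}\label{fact:split}
The following holds for every sufficiently large integer $b$.
Let $p\in\{2,3\}$, let $K$ be a field with a primitive $p$-th root of unity, and let $H$ be the character table of $\Z_p^b$ over $K$, of order $N=p^b$.
Then the columns can be indexed by a set $U\times E$ with $|E|=p^{\lfloor b/10^5\rfloor}$ so that
\[
H=L+S_1+\dots+S_{4b},
\]
where $\rank L\leq N^{1/10}$ and each $S_i$ is single-valued.
\end{fact}

\begin{lm}\label{lm:key}
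Let $S$ be a single-valued $N\times N$ matrix with columns indexed by $U\times E$.
Suppose that $f:(\{0,1\}^n)^3\to K$ is nonzero exactly on the disjoint triples and has cylinder rank $r$.
Then for every positive integer $t$ with $tN^2\leq n$ we have
\[
\Phi(C_S)\leq r^{2/t}\cdot N^{25/17}\cdot|E|^{-5/34}.
\]
\end{lm}

\begin{proof}
Let $X$ be the set of rows.
Choose $F:X\times U\to E$ such that $S(x,(u,e))=0$ whenever $e\neq F(x,u)$.
Call a triple $(x,u,e)$ \emph{wrong} if $e\neq F(x,u)$.
There are at most $N^2$ wrong triples.
We apply $F$ coordinatewise to tuples $\bar x\in X^t$ and $\bar u\in U^t$.

We first turn $f$ into a test for the equation $\bar e=F(\bar x,\bar u)$.
Reserve one of the $n$ coordinates for each pair consisting of a position $j\leq t$ and a wrong triple $(x,u,e)$.
Encode $\bar x$, $\bar u$ and $\bar e$ by three words in $\{0,1\}^n$ whose bits at this coordinate are $[x_j=x]$, $[u_j=u]$ and $[e_j=e]$, respectively.
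All other bits are $0$.
The three words are disjoint exactly when no $(x_j,u_j,e_j)$ is wrong.
Substituting them into $f$ gives a function
\begin{equation}\label{eq:test}
g(\bar x,\bar u,\bar e)=\sum_{i=1}^r\alpha_i(\bar x,\bar u)\,\beta_i(\bar x,\bar e)\,\gamma_i(\bar u,\bar e)
\end{equation}
that is nonzero if and only if $\bar e=F(\bar x,\bar u)$.

We may therefore define
\[
G(\bar x,\bar u)=
\frac{S^{\otimes t}\bigl(\bar x,(\bar u,F(\bar x,\bar u))\bigr)}
{g\bigl(\bar x,\bar u,F(\bar x,\bar u)\bigr)^2}.
\]
Then
\begin{equation}\label{eq:twice}
C_S^{\otimes t}=\sum_{\bar x,\bar u,\bar e,\bar e'}
G(\bar x,\bar u)\,g(\bar x,\bar u,\bar e)\,g(\bar x,\bar u,\bar e')\;
|\bar x\rangle_{P^+}|\bar x\rangle_{P^-}|\bar u,\bar e\rangle_{Q^+}|\bar u,\bar e'\rangle_{Q^-}.
\end{equation}
Indeed, a summand vanishes unless $\bar e=\bar e'=F(\bar x,\bar u)$, and in that case the choice of $G$ gives it the required coefficient.

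Expand both occurrences of $g$ in \eqref{eq:twice} by \eqref{eq:test}.
This writes $C_S^{\otimes t}$ as a sum of $r^2$ tensors $T_{ij}$, where $T_{ij}$ uses the $i$-th term of the first occurrence and the $j$-th term of the second.
Each $T_{ij}$ is a restriction of
\[
R=\Delta_{\{P^+,P^-,O\}}(N^t)\otimes\Delta_{\{Q^+,Q^-,O\}}(|U|^t)
\otimes\Delta_{\{P^+,Q^+\}}(|E|^t)\otimes\Delta_{\{P^-,Q^-\}}(|E|^t).
\]
To see this, let the four factors carry $\bar x$, $\bar u$, $\bar e$ and $\bar e'$, and apply the linear maps
\[
\begin{array}{lll}
\text{at }O:&|\bar x,\bar u\rangle&\longmapsto\ G(\bar x,\bar u)\,\alpha_i(\bar x,\bar u)\,\alpha_j(\bar x,\bar u)\in K,\\[2pt]
\text{at }P^+:&|\bar x,\bar e\rangle&\longmapsto\ \beta_i(\bar x,\bar e)\,|\bar x\rangle,\\[2pt]
\text{at }P^-:&|\bar x,\bar e'\rangle&\longmapsto\ \beta_j(\bar x,\bar e')\,|\bar x\rangle,\\[2pt]
\text{at }Q^+:&|\bar u,\bar e\rangle&\longmapsto\ \gamma_i(\bar u,\bar e)\,|\bar u,\bar e\rangle,\\[2pt]
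\text{at }Q^-:&|\bar u,\bar e'\rangle&\longmapsto\ \gamma_j(\bar u,\bar e')\,|\bar u,\bar e'\rangle.
\end{array}
\]
Since $|U|=N/|E|$, inequality \eqref{eq:subadd} and the table of prices give
\[
\Phi(C_S)^t\leq r^2\,\Phi(R)
=r^2\Bigl(N^{25/34}\,(N/|E|)^{25/34}\,|E|^{10/17}\Bigr)^t
=r^2\Bigl(N^{25/17}|E|^{-5/34}\Bigr)^t.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:support}]
Fix $b$ so large that Fact \ref{fact:split} holds and that, for both $p=2$ and $p=3$,
\[
N^{-1/34}\leq\tfrac12\qquad\text{and}\qquad|E|^{5/34}\geq32b.
\]
Put $c=9^{-b}$ and $t=\lfloor cn\rfloor$, so that $tN^2\leq n$.
Since $f\neq0$, we may assume $t\geq1$.
We may also assume that $K$ is algebraically closed.

Choose $p\in\{2,3\}$ different from the characteristic of $K$, and let $r=\crk_Kf$.
The map $M\mapsto C_M$ is linear.
Hence Fact \ref{fact:split}, inequality \eqref{eq:subadd} and Lemmas \ref{lm:lowrank} and \ref{lm:key} give
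\[
N^{25/17}=\Phi(C_H)\leq\Phi(C_L)+\sum_{i=1}^{4b}\Phi(C_{S_i})
\leq N^{25/17}\Bigl(\frac12+\frac{r^{2/t}}8\Bigr).
\]
Thus $r^{2/t}\geq4$, that is, $r\geq2^t$.
\end{proof}

\section{One prime at a time}\label{sec:primes}

A composite gate gives us several functions over fields of different characteristics, and none of them has to be nonzero on all the disjoint triples.
So we first extend Theorem \ref{thm:support} to smaller supports.
Tomar \cite{Tom} also treats a composite output gate by proving a one-sided statement for each prime, for other gates and by another method.

Call a function on $(\{0,1\}^n)^3$ \emph{one-sided} if it vanishes on every triple that is not disjoint.
A triple of words of length $7k$ is \emph{balanced} if each of the seven patterns $(x_j,y_j,z_j)\neq(1,1,1)$ occurs exactly $k$ times.
Balanced triples are disjoint, and permutations of the coordinates act transitively on them.
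Below, $c\leq1$ is the constant from Theorem \ref{thm:support}.

\begin{lm}\label{lm:density}
Let $K$ be a field, let $k\geq1$, and let $f:(\{0,1\}^{7k})^3\to K$ be one-sided.
Then the fraction $\delta$ of balanced triples on which $f$ is nonzero satisfies
\[
\delta\leq6(k+1)^8\,2^{-ck}\cdot\crk_Kf .
\]
\end{lm}

\begin{proof}
Assume $\delta>0$.
Every disjoint triple $a$ of length $k$ can be extended to a balanced triple $av$ by appending a triple $v$ of length $6k$.
The padding $v$ can be chosen to depend only on how often each pattern occurs in $a$.
So a set $V$ of at most $(k+1)^7$ paddings serves all $a$.

For $v\in V$ and a permutation $\sigma$ of the $7k$ coordinates, define $f_{\sigma,v}(a)=f(\sigma(av))$ on all triples $a$ of length $k$.
Each $f_{\sigma,v}$ is one-sided and has cylinder rank at most $\crk_Kf$.
If $av$ is balanced and $\sigma$ is uniformly random, then $f_{\sigma,v}(a)\neq0$ with probability $\delta$.

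Choose $s=\lceil2k/\delta\rceil\leq3k/\delta$ independent random permutations.
For a fixed disjoint $a$, the probability that all the resulting functions $f_{\sigma,v}$ vanish at $a$ is at most $(1-\delta)^s\leq\exp(-2k)<7^{-k}$.
There are $7^k$ disjoint triples of length $k$.
Hence for some choice of the permutations every disjoint $a$ lies in the support of one of these $s|V|$ functions.

Now take a linear combination of these functions over the algebraic closure of $K$.
Its value at each disjoint $a$ is a nonzero linear form in the coefficients.
The field is infinite, so some choice of the coefficients makes all these values nonzero.
By Theorem \ref{thm:support},
\[
2^{ck-1}\leq\frac{3k}{\delta}\,(k+1)^7\crk_Kf.\qedhere
\]
\end{proof}

\begin{cor}\label{cor:cover}
Suppose that the set of disjoint triples of length $n$ is the union of the supports of functions $f_1,\dots,f_s$ with values in arbitrary fields $K_1,\dots,K_s$.
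Then $\sum_i\crk_{K_i}f_i\geq2^{\Omega(n)}$.
\end{cor}

\begin{proof}
Put $k=\lfloor n/7\rfloor$ and set all coordinates after the first $7k$ to zero.
The restricted functions are one-sided, and their supports cover the balanced triples.
Add up the bounds of Lemma \ref{lm:density}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nof}]
A nondeterministic protocol of cost $C$ covers the disjoint triples by at most $2^C$ cylinder intersections, none of which contains any other triple.
The indicator of a cylinder intersection has cylinder rank at most $1$, so Corollary \ref{cor:cover} gives $C=\Omega(n)$.
The upper bound is trivial.
\end{proof}

We next allow tests that force different answers.
A \emph{list of length $\ell$} consists of functions $f_1,\dots,f_\ell$, each with values in its own field, and bits $b_1,\dots,b_{\ell+1}$.
It returns $b_i$ for the least $i$ such that $f_i$ is nonzero at the input, and $b_{\ell+1}$ if there is no such $i$.

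\begin{prp}\label{prp:list}
For every $\ell$ there is $c_\ell>0$ such that, for all sufficiently large $n$, no list of length $\ell$ whose functions have cylinder rank at most $2^{c_\ell n}$ computes $\FIRST_n$.
\end{prp}

\begin{proof}
We use induction on $\ell$.
A list of length $0$ is constant, so we can take $c_0=1$.
Let $\ell\geq1$ and $c_\ell=c\cdot c_{\ell-1}/200$.
Suppose that a list with functions of cylinder rank at most $r=2^{c_\ell n}$ computes $\FIRST_n$.
Put $k=\lfloor n/15\rfloor$ and $n'=\lfloor ck/8\rfloor$.
For large $n$ we have $r\leq2^{ck/2}$ and $r\leq2^{c_{\ell-1}n'}$.

Among the first $14k$ coordinates keep the $7k$ odd ones if $b_1=0$, and the $7k$ even ones if $b_1=1$.
Let $a$ be the triple on the kept coordinates.
Let $a'$ be the triple on the coordinates $14k+1,\dots,14k+n'$, and set all remaining coordinates to zero.

If $a$ is not disjoint, then $\FIRST_n$ equals $1-b_1$, and so $f_1(a,a')=0$.
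Thus $f_1(\cdot,a')$ is one-sided for each of the $8^{n'}\leq2^{3ck/8}$ values of $a'$.
By Lemma \ref{lm:density}, the fraction of balanced $a$ such that $f_1(a,a')\neq0$ for some $a'$ is at most
\[
2^{3ck/8}\cdot6(k+1)^8\,2^{-ck}\cdot2^{ck/2}=6(k+1)^8\,2^{-ck/8}.
\]
For large $n$ this is less than $1$, so we can fix a balanced $a$ with $f_1(a,a')=0$ for all $a'$.
Since $a$ is disjoint and $14k$ is even, the function computed is now $\FIRST_{n'}(a')$.
The first test never succeeds and can be deleted.
This contradicts the induction hypothesis.
\end{proof}

It remains to turn gates into tests.
A bound on $\crk_\Z$ of a Boolean function is also a bound on its cylinder rank over every field.

\begin{lm}\label{lm:gate}
Let $g_1,\dots,g_s$ be Boolean functions with $\crk_\Z g_i\leq\rho$, where $\rho\geq1$.
Let $w_1,\dots,w_s$ be nonnegative integers, let $p^a$ be a prime power dividing $m$, and let $B\subseteq\Z_{p^a}$.
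Then the indicator of the condition $\sum_iw_ig_i\bmod p^a\in B$ has cylinder rank at most $((s+1)\rho)^m$ over $\F_p$.
\end{lm}

\begin{proof}
By Lucas's theorem, the functions $v\mapsto\binom vj\bmod p$ with $j<p^a$ have period $p^a$.
Their values at $0,\dots,p^a-1$ form a unitriangular matrix, so they span all functions from $\Z_{p^a}$ to $\F_p$.
Moreover, $\binom{\sum_iw_ig_i}{j}$ is the $j$-th elementary symmetric polynomial in the bits $g_i$, with $g_i$ repeated $w_i$ times.
So our indicator is a polynomial of degree less than $m$ in $g_1,\dots,g_s$.
It has at most $(s+1)^m$ monomials, each of cylinder rank at most $\rho^m$.
\end{proof}

\begin{thm}\label{thm:general}
Fix $m\geq2$ and a sequential set $A\subseteq\Z_m$.
Suppose that a gate $\MOD_m^A$ computes $\FIRST_n$ from $s$ Boolean functions of cylinder rank at most $\rho$ over $\Z$.
Then $(s+1)\rho\geq2^{\Omega(n)}$.
\end{thm}

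\begin{proof}
Apply Lemma \ref{lm:gate} to each test of a fixed decision list for $A$, and use Proposition \ref{prp:list}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:cnf} and \ref{thm:seq}]
We use an observation of H\aa stad and Goldmann \cite{HG}.
A function of two input bits ignores at least one of the words $x,y,z$.
Hence the sum formed by a middle gate can be written as $\lambda(x,y)+\mu(x,z)+\nu(y,z)$, with values in $\Z_{m'}$.
If this gate has accepting set $B$, then its output is
\[
\sum_{\substack{i,j,l\in\Z_{m'}\\ i+j+l\in B}}[\lambda(x,y)=i]\,[\mu(x,z)=j]\,[\nu(y,z)=l].
\]
So it has cylinder rank at most $\rho=(m')^3$ over $\Z$, and Theorem \ref{thm:seq} follows from Theorem \ref{thm:general}.

For Theorem \ref{thm:cnf}, note that two residues modulo $m$ differ if and only if they differ modulo one of the prime powers dividing $m$.
Thus, under either assumption on $A$, a gate $\MOD_m^A$ is a disjunction of at most $m$ conditions of the kind treated in Lemma \ref{lm:gate}.
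A circuit of size $s$, with or without the $\OR$-gate, therefore accepts the union of the supports of at most $ms$ functions of cylinder rank at most $((s+1)\rho)^m$.
Corollary \ref{cor:cover} gives $s\geq2^{\Omega(n)}$.
\end{proof}

\section{Concluding remarks and applications}\label{sec:concl}

The last proof uses little about the middle gates.
Their moduli may differ from gate to gate and may be as large as $2^{o(n)}$.
They may also be replaced by arbitrary symmetric gates with $2^{o(n)}$ incoming wires.

Theorem \ref{thm:general} also applies to linear threshold gates with arbitrary real weights.
Exponential lower bounds for $\MOD_m$ over such gates were proved for prime $m$ in \cite{Tom}, again from the results of \cite{OAI1,OAI2}.
For composite $m$ and large weights, that paper obtains polynomial bounds for inner product modulo $q$, under restrictions on the gates.
The following fact is proved in Section \ref{sec:routine}.

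\begin{fact}\label{fact:thr}
Every linear threshold function of $(x,y,z)\in(\{0,1\}^n)^3$ has cylinder rank $2^{O(\sqrt{n\log n})}$ over $\Z$.
\end{fact}

\begin{cor}
Fix $m\geq2$ and a sequential set $A\subseteq\Z_m$.
A gate $\MOD_m^A$ needs $2^{\Omega(n)}$ linear threshold gates, with arbitrary real weights, to compute $\FIRST_n$.\qed
\end{cor}

Modular circuits also describe programs over finite solvable groups \cite{BST}.
A program of length $\ell$ over a group $G$ has $\ell$ instructions.
The $t$-th instruction reads one input bit and, according to its value, produces one of two elements of $G$.
We call the produced element $g_t$.
The program accepts if $g_1\cdots g_\ell$ equals a prescribed element of $G$.

\begin{thm}
Let $G$ be a finite group with a nilpotent normal subgroup $M$ such that $G/M$ is nilpotent of class at most $2$.
Then programs over $G$ that compute $\FIRST_n$ have length $2^{\Omega(n)}$.
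\end{thm}

\begin{proof}
Let $Q=G/M$, and let $q_t$ be the image of $g_1\cdots g_t$ in $Q$, with $q_0=1$.
Colour each instruction by $1$, $2$ or $3$, according to whether it reads a bit of $x$, $y$ or $z$.
Fix $t$.
For a set $I$ of colours, let $v_I\in Q$ be the image of the product of those among $g_1,\dots,g_t$ that have a colour in $I$.
Commutators in $Q$ are central, so sorting the factors by colour gives
\[
q_t=v_1v_2v_3\prod_{1\leq i<j\leq3}\bigl((v_iv_j)^{-1}v_{ij}\bigr).
\]
Each of the six elements $v_i,v_{ij}$ depends on at most two of the words $x,y,z$.
Consequently every Boolean function of $q_t$ and one input bit has cylinder rank at most $\rho=2|Q|^6$ over $\Z$.

Choose coset representatives $\tau:Q\to G$ with $\tau(1)=1$, and put $a_t=\tau(q_{t-1})\,g_t\,\tau(q_t)^{-1}\in M$.
Then
\[
g_1\cdots g_\ell=a_1\cdots a_\ell\,\tau(q_\ell),
\]
and $a_t$ is determined by $q_{t-1}$ and one input bit.
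The group $M$ is the direct product of its Sylow subgroups $M_p$.
Let $a_{t,p}$ be the component of $a_t$ in $M_p$.
In the group algebra $\F_p[M_p]$ we have
\[
a_{1,p}\cdots a_{\ell,p}=\prod_{t=1}^\ell\Bigl(1+\sum_{a\in M_p}[a_{t,p}=a]\,(a-1)\Bigr).
\]
Every product of $|M_p|$ elements of the augmentation ideal is zero.
Comparing coefficients, we see that the indicator of any given value of $a_{1,p}\cdots a_{\ell,p}$ is a polynomial over $\F_p$ of degree less than $|M|$ in the indicators $[a_{t,p}=a]$.
Its cylinder rank is therefore at most $(1+\ell|M|\rho)^{|M|}$.

The program rejects exactly when $q_\ell$ or one of the products $a_{1,p}\cdots a_{\ell,p}$ differs from its required value.
This is a list whose length depends only on $G$ and whose functions have cylinder rank polynomial in $\ell$.
Proposition \ref{prp:list} completes the proof.
\end{proof}

We end with three things that the method does not do.

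The first concerns accepting sets.
Suppose that $m=p^aq^b$, and view $A$ as a $0/1$ matrix indexed by $\Z_{p^a}\times\Z_{q^b}$.
Then $A$ is sequential if and only if it has no submatrix
$\left(\begin{smallmatrix}1&0\\0&1\end{smallmatrix}\right)$ or
$\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$.
Indeed, the first test that succeeds somewhere on such a submatrix would make one of its rows or columns constant.
Conversely, if there is no such submatrix, then the rows are ordered by inclusion.
So there is a row of zeros or a column of ones, and we can test for it, delete it and continue.
Thus for two primes the remaining output gates are those that can compute the exclusive or of a condition modulo $p^a$ and a condition modulo $q^b$.
For these we know no superpolynomial lower bound for a function in P, even at depth two.

The second is bottom fan-in three.
A bottom gate could then read bits of all three tuples $\bar x,\bar u,\bar e$ in Lemma \ref{lm:key}, and no site sees all of them.

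The third is $\AND$ itself.
It has cylinder rank one, so our argument does not apply to it, and the Constant Degree Hypothesis remains open.

\section{Routine matters}\label{sec:routine}

\subsubsection*{Proof of Fact \ref{fact:split}}
Let $\zeta\in K$ be a primitive $p$-th root of unity, so that $H(x,y)=\zeta^{\sum_jx_jy_j}$ for $x,y\in\Z_p^b$.
Fix a row $x$.
Let $v_j(y)\in\{0,\dots,p-1\}$ be the residue of $x_jy_j$, and let $v(y)=\sum_jv_j(y)$, with the sum taken in $\Z$.
Let $I_x$ be the set of integers at distance at most $b/200$ from the mean of $v$ over all $y$.
It consists of at most $d+1$ consecutive integers, where $d=\lfloor b/100\rfloor$.
By Hoeffding's inequality, the fraction of $y$ with $v(y)\notin I_x$ is at most
\[
\delta=2\exp(-b/80000).
\]

Let $v_0=\min I_x$.
The values of the functions $\binom{v-v_0}{i}$, for $0\leq i\leq d$, at $v=v_0,\dots,v_0+d$ form a unitriangular matrix.
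These functions are integer combinations of $\binom v0,\dots,\binom vd$.
Hence there are $\lambda_{x,i}\in K$ such that $\sum_{i\leq d}\lambda_{x,i}\binom vi=\zeta^v$ for all $v\in I_x$.
Put
\[
L(x,y)=\sum_{i\leq d}\lambda_{x,i}\binom{v(y)}i .
\]
Every row of $S=H-L$ then has at most $\delta N$ nonzero entries.

By Vandermonde's identity,
\[
\binom{v(y)}i=\sum_{i_1+\dots+i_b=i}\ \prod_{j=1}^b\binom{v_j(y)}{i_j},
\]
and each product depends on at most $i$ coordinates of $y$.
So all the rows of $L$ lie in the span of the functions of at most $d$ coordinates.
With $h_2$ denoting binary entropy, this gives
\[
\rank L\leq\sum_{i\leq d}\binom bi(p-1)^i\leq2^{(h_2(0.01)+0.01)b}\leq2^{b/10}\leq N^{1/10}.
\]

Let $|E|=p^{\lfloor b/10^5\rfloor}$ and $|U|=N/|E|$.
Since $(\ln3)/10^5<1/80000$, we have $\delta|E|\leq1/2$ for large $b$.
Identify the columns with $U\times E$ by a uniformly random bijection.
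For fixed $x$ and $u$, the probability that $S(x,(u,e))\neq0$ for at least $4b$ values of $e$ is at most
\[
\binom{|E|}{4b}\delta^{4b}\leq(\delta|E|)^{4b}\leq16^{-b}.
\]
There are at most $N^2\leq9^b$ pairs $(x,u)$, so for some bijection this happens for none of them.
For each pair $(x,u)$, put the $i$-th nonzero entry $S(x,(u,e))$, if there is one, into $S_i$.
The matrices $S_1,\dots,S_{4b}$ are single-valued and add up to $S$.\qed

\subsubsection*{Proof of Fact \ref{fact:thr}}
We reduce to exact thresholds, as Hansen and Podolskii do in \cite{HP}.
A threshold function of $3n$ bits has a representation with integer weights of $O(n\log n)$ bits \cite{Mur}.
So it has the form $[\lambda(x)+\mu(y)+\nu(z)\geq0]$, where $\lambda,\mu,\nu$ take integer values of absolute value less than $2^B$ and $B=O(n\log n)$.
Put
\[
v_k=\lfloor\lambda(x)/2^k\rfloor+\lfloor\mu(y)/2^k\rfloor+\lfloor\nu(z)/2^k\rfloor .
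\]
Then $v_B\leq0$ and $0\leq v_k-2v_{k+1}\leq3$.
Thus $v_{k+1}\geq0$ implies $v_k\geq0$, and $v_{k+1}\leq-2$ implies $v_k<0$.
Telescoping gives
\[
[v_0\geq0]=[v_B=0]+\sum_{k=0}^{B-1}[v_{k+1}=-1]\,\bigl([v_k=0]+[v_k=1]\bigr).
\]
Each bracket on the right asks whether three integers of $O(B)$ bits, determined by $x$, $y$ and $z$ respectively, have a given sum.
Chandra, Furst and Lipton \cite{CFL} solve this problem by a deterministic three-party number-on-the-forehead protocol with $O(\sqrt B)$ bits.
Its accepting transcripts partition the accepted inputs into $2^{O(\sqrt B)}$ cylinder intersections.
Hence each bracket, and therefore the whole right-hand side, has cylinder rank $2^{O(\sqrt B)}$ over $\Z$.\qed

\end{document}
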